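# Stability of three-dimensional compressible Couette flow at the threshold $Re^{-1}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Couette flow is nonlinearly stable for the isentropic compressible Navier–Stokes equations on $\mathbb T\times\mathbb R\times\mathbb T$ under $H^5$ perturbations of size $c\nu$, where $\nu$ is the viscosity. The best previous result required size $c\nu^{3/2}$ and additional low-frequency assumptions. The exponent $1$ matches the incompressible threshold and is saturated by the lift-up effect.

## 1. Introduction

Let $\mathbb T=\mathbb R/\ell\mathbb Z$. On $\mathbb T\times\mathbb R\times\mathbb T$, consider
$$\partial_t\rho+\operatorname{div}(\rho\mathbf u)=0,\qquad \rho(\partial_t+\mathbf u\cdot\nabla)\mathbf u+\nabla P(\rho)=\mathcal A\mathbf u,\qquad \mathcal A=\nu\Delta+\mu\nabla\operatorname{div}.\tag{1.1}$$
The pressure is smooth near $1$, and $P'(1)=1$. Since $\ell$ is arbitrary, rescaling covers every fixed Mach number. We write $\mathbf u=(y,0,0)+v$.

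For a function $g$, let $g_0$ be its average in $x$ and $g_{00}$ its average in $(x,z)$. Put $g_{\ne}=g-g_0$ and $g^{\rm sh}(t,x,y,z)=g(t,x+ty,y,z)$.

### Previous results

For incompressible flow in three dimensions, Bedrossian, Germain and Masmoudi [BGM] proved stability for Sobolev perturbations of size $c\nu^{3/2}$. Wei and Zhang [WZ] improved this to $c\nu$.

For (1.1), the linear theory is due to Antonelli, Dolce and Marcati [ADM] in two dimensions and to Zeng, Zhang and Zi [ZZZ] in three. Nonlinear stability in two dimensions was proved by Huang, Li and Xu [HLX] for exponents above $11/3$, and by M. Li, C. Wang and Zhifei Zhang [LWZ] with exponent $1$.

In three dimensions, the best result known to us is that of R. Li, F. Wang, L. Xu and Zeren Zhang [LWXZ]. They prove stability when three quantities are at most $c\nu^{3/2}$: the $H^5$ norm of the perturbation, the $L^1$ norm of $(\rho-1,\rho v_2)$, and the $H^2$ norm of certain antiderivatives of the data.

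### New results

**Theorem 1.** *Fix $\ell$, $P$ and $C_0$. There are $c,C,\nu_0>0$ with the following property. Suppose that $0<\nu\le\nu_0$, $0\le\mu\le C_0\nu$, and*
$$\|(\rho_{in}-1,v_{in})\|_{H^5}\le\varepsilon\le c\nu .$$
*Then (1.1) has a unique global solution with $(\rho-1,v)\in C([0,\infty);H^5)$ and $v\in L^2_{loc}H^6$. For all $t\ge0$,*
$$\|(\rho-1,v_2,v_3)_0\|_{H^3}+\nu\|\nabla v_{1,0}\|_{H^2}\le C\varepsilon,\tag{1.2}$$
$$\|(v_1,v_3)^{\rm sh}_{\ne}\|_{H^2}+\nu^{1/6}\|(\rho,v_2)^{\rm sh}_{\ne}\|_{H^2}\le C\varepsilon e^{-c\nu^{1/3}t}.\tag{1.3}$$
*If also $\|(\rho_{in}-1,\rho_{in}v_{2,in})\|_{L^1}\le\varepsilon$, then*
$$\sup_{t\ge0}\|v(t)\|_{L^\infty}\le C\varepsilon/\nu.\tag{1.4}$$

Thus the exponent drops from $3/2$ to $1$ at the same regularity. The antiderivative assumption disappears, and the $L^1$ assumption is used only for (1.4). For its smaller data, [LWXZ] also gives bounds in higher norms and a finer bound on $v_{1,00}$. We do not claim those refinements.

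**Proposition 2.** *There are $v^*$ with $\|v^*\|_{H^5}=1$ and $c'>0$ such that, for $\varepsilon\le c'\nu$, the solution with data $\rho_{in}=1$, $v_{in}=\varepsilon v^*$ satisfies*
$$\min\{\|v(1/\nu)\|_{L^\infty},\ \|\nabla v(1/\nu)\|_{L^\infty}\}\ge c'\varepsilon/\nu .$$

So data of size $c'\nu$ already produce a deviation that does not vanish as $\nu\to0$. The exponent $1$ is optimal in this sense. We do not prove transition to turbulence for larger data.

### Method

The main obstacle is the streak $v_{1,0}$, which reaches a size independent of $\nu$. We separate two time scales.

1. Until $T\approx\nu^{-1/3}|\log\nu|^{1/3}$ the streak is small. A weighted algebra that records decay like $e^{-c\nu t^3}$, together with one normal form, shows that the nonzero modes fall below $\nu^{100}$.
2. After $T$, polynomial losses in $\nu$ are harmless. A monotone Fourier weight of polynomial range then controls the flow around the streak, with no change of coordinates.

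The good unknown and acoustic cross term of Section 2 adapt [ADM, ZZZ]. Integration by parts in time through the continuity equation is used in [LWXZ]. Bounded time-dependent multipliers are used as in [BGM], and the weaker control of $v_1$ follows [WZ]. The monotone weight is inspired by positive commutators [GNRS] and escape functions [FS]. Section 4.1 follows the energy method of [MN].

### Conventions

Set $\sigma=\log\rho$ and $L=\partial_t+y\partial_x$. Then
$$\begin{aligned}L\sigma+\operatorname{div}v&=f:=-v\cdot\nabla\sigma,\\ Lv+v_2e_1+\nabla\sigma-\mathcal Av&=F:=-v\cdot\nabla v-\nabla G_1(\sigma)+G_2(\sigma)\mathcal Av,\end{aligned}\tag{1.5}$$
where $G_1=O(\sigma^2)$ is smooth and $G_2=e^{-\sigma}-1$.

We use the standard Sobolev product, commutator and composition inequalities. We also use the standard local theory, which applies in sheared coordinates: an $H^5$ solution exists, is unique, and continues while its $H^3$ norm is bounded and $\|\sigma\|_{L^\infty}$ is small. By approximation, it suffices to prove a priori bounds for smooth solutions.

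Throughout, $\nu$ and $\varepsilon/\nu$ are small. We write
$$\lambda=\nu^{-1/3},\quad \tilde\nu=\nu+\mu,\quad b=v_{1,0},\quad v^\circ=v-be_1,\quad Z=(\sigma,v^\circ).$$
The subscript $h$ selects components $1$ and $3$. The frequency is $\xi=(k,\eta,l)$, and nonzero values of $|k|,|l|$ are at least $k_0=2\pi/\ell$. In formulas that are pointwise in $\xi$, functions are identified with their Fourier transforms. Primes on a symbol mean evaluation at $\xi'$ or $\xi''$.

Fix a smooth nonincreasing $\psi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
$$\varphi=1-\psi(\nu|\xi|),\qquad \mathfrak d=\nu|\xi|^2\langle\nu\xi\rangle^{-2}.$$

## 2. The linear structure

A dot denotes $\partial_t-k\partial_\eta$, the Fourier form of $L$. Define
$$n=\xi/|\xi|,\qquad j=e_3\times n,\qquad a=n\cdot v,\qquad w=v-an.$$
We have $|\xi|^{\cdot}=-n_1n_2|\xi|$ and $\dot n=-n_1(e_2-n_2n)$. Hence
$$\begin{aligned}\dot\sigma&=-i|\xi|a+f,\\ \dot a&=-i|\xi|\sigma-(n_1n_2+\tilde\nu|\xi|^2)a-2n_1w_2+n\cdot F,\\ \dot w+\nu|\xi|^2w&=(2n_1n-e_1)w_2+aj+F-(n\cdot F)n.\end{aligned}\tag{2.1}$$

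For $k\ne0$, set $\theta=i\sigma/|\xi|+\nu a$ and $u=w-\theta j$. Then $\xi\cdot u=0$ and $w_2=u_2+n_1\theta$. Substitution gives
$$\dot u+\nu|\xi|^2u=\big\{(2n_1n-e_1)w_2-n_1\theta(e_1+2n_2j)\big\}+(2\nu n_1v_2+\nu\mu|\xi|^2a)j+\mathcal F,\tag{2.2}$$
where $\mathcal F=F-(n\cdot F)(n+\nu j)-ifj/|\xi|$. The braces have second component $2n_1n_2u_2$ and third component $2n_1n_3w_2$. In particular, $Q=|\xi|^2u_2$ satisfies
$$\dot Q+\nu|\xi|^2Q=\nu\mu k|\xi|^3a+2\nu k^2v_2+|\xi_h|^2F_2-\nu k\,\xi\cdot F-ikf-\eta\,\xi_h\cdot F_h.\tag{2.3}$$

Define the acoustic energy by
$$E_a=|\sigma|^2+|a|^2+2\beta\operatorname{Re}(i\sigma\bar a),\qquad \beta=\frac{n_1n_2}{2\langle\xi\rangle}+\frac{\tilde\nu|\xi|}{4\langle\tilde\nu\xi\rangle^2}.$$
Since $|\beta|\le3/8$, we have $E_a\approx|\sigma|^2+|a|^2$. Also $|\beta|\lesssim\langle\nu\xi\rangle^{-1}$.

**Lemma 3.** *Apart from the terms containing $f$ or $F$,*
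$$\dot E_a+n_1n_2E_a+c(\mathfrak d|\sigma|^2+\nu|\xi|^2|a|^2)\le Cn_1^2E_a+C|n_1u_2|E_a^{1/2}.$$
*For $k=0$ the right side is zero.*

*Proof.* By (2.1),
$$\begin{aligned}\dot E_a+n_1n_2E_a={}&-2\tilde\nu|\xi|^2|a|^2+(2\beta|\xi|-n_1n_2)(|a|^2-|\sigma|^2)\\&+2(\dot\beta-\beta\tilde\nu|\xi|^2)\operatorname{Re}(i\sigma\bar a)+O(|n_1w_2|E_a^{1/2}).\end{aligned}$$
Let $d=\tilde\nu|\xi|^2\langle\tilde\nu\xi\rangle^{-2}\approx\mathfrak d$. Then
$$2\beta|\xi|-n_1n_2=\tfrac12d+O(n_1^2),\qquad |\dot\beta-\beta\tilde\nu|\xi|^2|\le\tfrac14d\tilde\nu|\xi|+C(n_1^2+\nu|k|).$$
Now use
$$\tfrac12d\tilde\nu|\xi||\sigma||a|\le\tfrac14d|\sigma|^2+\tfrac14\tilde\nu|\xi|^2|a|^2,\qquad C\nu|k||\sigma||a|\le\tfrac14\tilde\nu|\xi|^2|a|^2+Cn_1^2|\sigma|^2,$$
and $|w_2|\le|u_2|+C|n_1|E_a^{1/2}$. ∎

## 3. The first time scale

### 3.1 A weighted algebra

Let $\vartheta>0$ be a small constant, independent of $\nu$. Set $\tau=1+t/\lambda$ and $\Gamma=\vartheta^3\tau^3$. Define $T$ by $\Gamma(T)=200\log(1/\nu)$. For small $\nu$ we have $\lambda\le T\le\lambda^{1.01}$. In this section $t\le T$.

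Let $\xi(s)=\xi+(t-s)ke_2$. Put $\delta=0$ for $k=0$, and otherwise
$$\delta(t,\xi)=2\int_0^t\dot\Gamma(s)\,\psi\Big(\frac{|\xi(s)|}{\vartheta\lambda\tau(s)}\Big)ds .$$
The integrand is supported in a set of length $O(\vartheta\lambda\tau(t))$, so $\delta\le C\vartheta\Gamma$. We take $\vartheta$ so small that $\delta\le\Gamma/1200$. Then $e^\delta\le\nu^{-1/6}$.

For small $\nu$ we also have $|\nabla_{\eta,l}\delta|\le C\Gamma/(\vartheta\lambda)\le\nu^{1/6}$. Considering separately $|\xi-\xi'|\le\nu^{-1/6}$ and its complement gives
$$e^{|\delta-\delta'|}\lesssim\langle\xi-\xi'\rangle\qquad\text{if }k=k'.\tag{3.1}$$
Define
$$\omega=\langle k,\eta+kt,l\rangle,\qquad \omega_*=\omega+e^\Gamma1_{k\ne0},\qquad B=e^{-\delta}\omega^2\omega_*.$$

**Lemma 4.** *Uniformly in $t$ and $\nu$,*
$$\|B(|g_1|*|g_2|)\|_{L^2}\lesssim\|Bg_1\|_{L^2}\|Bg_2\|_{L^2}.$$
*If both factors are supported in $k\ne0$, the right side gains a factor $e^{-\Gamma/2}$.*

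*Proof.* Let $\xi=\xi'+\xi''$, and assume by symmetry that $\omega''\le\omega'$. Since $\|\omega^{-2}\|_{L^2}\lesssim1$, it suffices to prove $B\lesssim B'B''(\omega'')^{-2}$. There are four cases.

- If $k'=k''=0$, this is immediate.
- If $k',k''\ne0$, then $B\lesssim e^{\Gamma/4}B'$ and $B''\ge e^{3\Gamma/4}(\omega'')^2$. This also gives the gain.
- If $k''=0\ne k'$, then (3.1) gives $B\lesssim\omega''B'$, and $B''=(\omega'')^3$.
- If $k'=0\ne k''$, then (3.1) gives $B\lesssim(\omega')^3e^{\Gamma-\delta''}\le B'B''(\omega'')^{-2}$. ∎

For $t_*\le T$, write $\|g\|_p=\|Bg\|_{L^p(0,t_*;L^2)}$.

### 3.2 The energy

Set
$$\Lambda=\langle k,\eta/\lambda,l\rangle,\qquad r=\langle\xi\rangle/\Lambda\in[1,\lambda],\qquad J=\langle\xi\rangle\Lambda,\qquad [U]=\langle k\rangle|U_1|+\Lambda|U_3|.$$
The symbols $\Lambda,\langle k\rangle,\langle\xi\rangle,\langle\nu^{1/2}\xi\rangle$ are submultiplicative up to constants. In particular, $[gU]\lesssim(\Lambda|g|)*[U]$. Note also that $\langle\nu^{1/2}\xi\rangle\le\Lambda$.

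Extend $u_h$ to $k=0$ by $u_h=v_h$. The normal form is built from
$$\chi=\partial_y\langle\nabla\rangle^{-2}\sigma,\qquad V=\partial_y(1-\nu\Delta)^{-1}u_h,\qquad N=\chi V,\qquad R=1_{k\ne0}\,\eta\,\xi_h\cdot\widehat N.$$
With $\alpha=\max\{r^{-1},\min(1,\nu|\xi|)\}$, define
$$E=\begin{cases}\Lambda^4(\alpha E_a+|u_3|^2+\lambda^{-2}|u_1|^2)+|Q-R|^2,&k\ne0,\\ \Lambda^4(E_a+|w_2|^2+|w_3|^2),&k=0.\end{cases}$$
Let $E^{\rm vel}$ be the same expression with $E_a$ replaced by $|a|^2$. Put
$$\zeta=E^{1/2}+|R|,\qquad \zeta_*=\langle\nu\xi\rangle^{-1}\zeta+(E^{\rm vel})^{1/2}+|R|\lesssim\zeta.$$

For $k\ne0$ we have $|n_1|+|n_3|\lesssim r^{-1}$ and $\Lambda^2|\theta|\lesssim r^{-1/2}\zeta_*$. Also $|ku_1|\le|\eta u_2|+|lu_3|$. It follows that
$$\begin{gathered}\Lambda^2|\sigma|\lesssim r^{1/2}\zeta,\qquad \Lambda^2(|v_2|+\langle\nu\xi\rangle^{-1}|\sigma|)\lesssim r^{1/2}\zeta_*,\\ \Lambda[v^\circ]+\lambda^{-1}\Lambda^2|v_1^\circ|\lesssim\zeta_*,\qquad \Lambda^2|v_h-u_h|\lesssim r^{-1/2}\zeta_*1_{k\ne0}.\end{gathered}\tag{3.2}$$
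These also hold for $k=0$, even without the factors $r^{1/2}$. For $k\ne0$, in addition,
$$\Lambda^2(|u_2|+|w_2|+|n_1\theta|+\nu|n_1v_2|)\lesssim r^{-3/2}\zeta.\tag{3.3}$$

Let $X=X_1+X_2$, where
$$\begin{aligned}X_1&=\|\zeta\|_\infty+\nu^{1/2}\||\xi|\zeta_*\|_2+\lambda^{-1/2}\|\tau\zeta_{\ne}\|_2+\|\langle\xi\rangle^{-1}\zeta_{\ne}\|_2,\\ X_2&=\lambda^{-1}\|\tau^{-1}Jb\|_\infty+T^{-1}\nu^{1/2}\|\nabla Jb\|_2.\end{aligned}$$
At $t_*=0$ we have $X\lesssim\varepsilon$, because $B\approx\langle\xi\rangle^3$ and $\|BR\|_{L^2}\lesssim\nu^{-1/2}\varepsilon^2$ there. Assuming $X\le\nu$, we will prove
$$X^2\lesssim\varepsilon^2+\lambda^3X^3.\tag{3.4}$$
Since $\lambda^3=1/\nu$, continuity then gives $X\lesssim\varepsilon$ up to time $T$.

Let $\Phi$ be any of $\langle\nu\nabla\rangle^{-1}\sigma$, $v_2$, $v_3$, $\lambda^{-1}v_1^\circ$. From (3.2) and $|k|r\le\langle\xi\rangle$,
$$\begin{aligned}\|\Lambda^2(\sigma,v_2,v_3)\|_\infty&\lesssim\lambda^{1/2}X,&\|\tau\Lambda^2(\sigma,v_2,v_3)_{\ne}\|_2&\lesssim\lambda X,\\ \|\tau^{-1}\Lambda^2v_1\|_\infty&\lesssim\lambda X,&\|\Lambda^2\nabla v\|_2&\lesssim T\lambda^{3/2}X,\\ \|\Lambda^2\partial_x\Phi\|_2&\lesssim\lambda^{3/2}X,&\|\Lambda^2\nabla\Phi\|_2&\lesssim\lambda^2X,\\ \|\Lambda\partial_x(\sigma,v)\|_2&\lesssim\lambda X,&\|\Lambda\nabla(\sigma,v)\|_2&\lesssim\lambda^2X.\end{aligned}\tag{3.5}$$

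If a smooth function $G$ vanishes to order $i\in\{1,2\}$ at $0$, then
$$\|B\Lambda^2G(\sigma)\|_{L^2}\lesssim\|B\Lambda^2\sigma\|_{L^2}^i.\tag{3.6}$$
To see this, apply Lemma 4 to a Taylor polynomial of high fixed degree, and the usual $H^5$ composition estimate to the remainder. The weighted norm is equivalent to the $H^5$ norm up to a fixed power of $\nu$. This loss is absorbed by the high degree, because $\|\sigma\|_{L^\infty}\lesssim\nu^{1/2}$.

Now $\|B\Lambda^2\sigma\|_{L^2}^2\lesssim\|B\zeta_0\|_{L^2}^2+\lambda\|B\zeta_{\ne}\|_{L^2}^2$ and $\|\Lambda\mathcal Av\|_2\lesssim\nu\lambda\|\Lambda^2\nabla v\|_2$. So (3.5) and (3.6) give
$$\|\Lambda^2G_1\|_2+\|\Lambda(G_2\mathcal Av)\|_2\lesssim\lambda^{3/2}X^2,\qquad \|f\|_2+\|\Lambda F\|_2\lesssim\lambda^{5/2}X^2\le X.\tag{3.7}$$

### 3.3 The normal form

The dangerous term in (2.3) is the contribution of $v_2\partial_yv_h$ to $F_h$. The next lemma removes its acoustic part.

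**Lemma 5.** *We have $F_h=-LN+F^\sharp$, where*
$$\|[F^\sharp]_{\ne}\|_2+\|[N]_{\ne}\|_2\lesssim\lambda^{3/2}X^2,\qquad \|R\|_\infty+\|\langle\nu^{1/2}\xi\rangle R\|_2\lesssim\lambda^3X^2.$$

*Proof.* The continuity equation gives $v_2=L\chi+g+\tilde g$, with $\tilde g=-\partial_y\langle\nabla\rangle^{-2}f$ and
$$g=\langle\nabla\rangle^{-2}\big((1-\Delta_h)v_2+\partial_y\nabla_h\cdot v_h\big)-[L,\partial_y\langle\nabla\rangle^{-2}]\sigma.$$
The commutator has symbol $O(|k|\langle\xi\rangle^{-2})$. By (3.2),
$$J|g|+\Lambda|\chi|\lesssim\zeta,\qquad \Lambda|\tilde g|\le|f|.\tag{3.8}$$
Since $L$ is a derivation,
$$F^\sharp=-v_h\cdot\nabla_hv_h-v_2(\partial_yv_h-V)-(g+\tilde g)V+\chi LV-\nabla_hG_1+G_2(\mathcal Av)_h.$$
The last two terms are covered by (3.7). For the others, note that a product with output frequency $k\ne0$ has at least one factor with $k\ne0$.

*First term.* We have $\Lambda|v_h|+[\nabla_hv_h]\lesssim\zeta+J|b|$. The resulting bound is
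$$\|\tau^{-1}(\zeta+J|b|)\|_\infty\|\tau\zeta_{\ne}\|_2\lesssim\lambda^{3/2}X^2.$$

*Second term.* Let $\mathcal P=(1+\nu|\xi|^2)^{-1}$. Using $1-\mathcal P\le\nu^{1/2}|\xi|$ and $|\eta|\le\lambda\Lambda$, we get
$$[\partial_yv_h-V]\lesssim\lambda^{1/2}\zeta_{\ne}+\lambda^{-1/2}|\xi|\zeta_*+\lambda^{-1/2}J|b|.$$
The first two summands are $O(\lambda X)$ in $\|\cdot\|_2$. Pair them with $\|\Lambda v_2\|_\infty\lesssim\lambda^{1/2}X$. Pair the last with $\|\tau\Lambda v_{2,\ne}\|_2\lesssim\lambda X$.

*Third term.* Since $[V]\lesssim\lambda\zeta+J|b|$,
$$\|\tau^{-1}[V]\|_\infty\lesssim\lambda X,\qquad \|[V]_{\ne}\|_2\lesssim\lambda^{3/2}X.\tag{3.9}$$
By (3.7) and (3.8), $\|\Lambda g_0\|_\infty+\|\Lambda g_{\ne}\|_2+\|\Lambda\tilde g\|_2\lesssim X$. This gives the bound $(\lambda^{3/2}+T)X^2$. The bound for $[N]_{\ne}$ also follows from (3.8) and (3.9).

*Fourth term.* We claim that
$$[LV]\lesssim\zeta_{\ne}+|\xi|\zeta_*+\lambda^{-1/2}J|b|+\lambda^{3/2}(\Lambda|F|+|f|).$$
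We use $|(\eta\mathcal P)^{\cdot}|\lesssim|k|$, $|\xi|\mathcal P\le\lambda^{3/2}$, and $\nu|\xi|^2\mathcal P\le\min(1,\nu^{1/2}|\xi|)$. For $k\ne0$, the claim then follows term by term from (2.2), (3.2) and (3.3). For $k=0$, it follows from
$$Lb=-v_2+\nu\Delta b+F_1,\qquad Lv_3=-\partial_z\sigma+(\mathcal Av)_3+F_3.$$
Thus $\|[LV]\|_2\lesssim\lambda^{3/2}X$, while $\|\Lambda\chi\|_\infty\lesssim X$.

*The correction $R$.* We have $\langle\nu^{1/2}\xi\rangle J|\chi|\le\Lambda^2|\sigma|\lesssim\lambda^{1/2}\zeta$. Submultiplicativity therefore gives
$$\langle\nu^{1/2}\xi\rangle|R|\lesssim\lambda^{3/2}\Big(\zeta*\big(\min(\lambda^{3/2},|\xi|)\zeta_*\big)+\zeta_{\ne}*J|b|\Big).$$
Both convolutions are $O(\lambda^{3/2}X^2)$ in $\|\cdot\|_2$ and in $\|\cdot\|_\infty$. ∎

### 3.4 The energy inequality

Set $q=1_{k\ne0}(\lambda^{-1}+|k||\xi_h|/|\xi|^2)$ and
$$\mathfrak f=\Lambda^2\big(\langle\nu\xi\rangle^{-1}|f|+|F_2|+|F_3|\big)+1_{k\ne0}(\Lambda\langle k\rangle+\lambda^{-1}\Lambda^2)|F_1|.$$
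We claim that, with constants independent of $\vartheta$,
$$\dot E+2c_1\nu|\xi|^2\zeta_*^2\le C_1qE+2\varphi^2\Lambda^4\operatorname{Re}(f\bar\sigma)+C\mathcal S,\tag{3.10}$$
where
$$\mathcal S=\zeta_*\mathfrak f+1_{k\ne0}|\xi|\zeta_*([F^\sharp]+[N])+(1+\nu|\xi|^2)|R|^2.$$

For $k=0$, this follows from (2.1) and Lemma 3. For $k\ne0$, the terms are as follows.

- We have $|\dot\Lambda|\le\Lambda/\lambda$ and $n_1^2+|n_1|/r\lesssim q$.
- Where $\alpha=r^{-1}$, we have $\dot\alpha/\alpha=n_1n_2+O(q)$. This cancels the term $n_1n_2E_a$ of Lemma 3. Elsewhere $\mathfrak d\gtrsim1$, and the error $O(|n_1|)$ is at most a small multiple of $\mathfrak d$ plus $Cn_1^2$.
- The terms containing $\nu\mu$ in (2.2) and (2.3) contribute $O(\nu r^{3/2})\,\nu|\xi|^2\zeta_*^2$, which is absorbed.
- By (3.3), all other linear couplings contribute $O(q\zeta^2)$.
- In the equation for $Q-R$, the last term of (2.3) is replaced by $k\,\xi_h\cdot N-\eta\,\xi_h\cdot F^\sharp-\nu|\xi|^2R$.
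- The remaining forcing terms contribute $O(\zeta_*\mathfrak f)$, apart from $2\Lambda^4\alpha\operatorname{Re}(f\bar\sigma)$. Here we use $|\beta|\lesssim\langle\nu\xi\rangle^{-1}$, $\Lambda^2|n\cdot F|\lesssim\mathfrak f$ and $|k|\langle\nu\xi\rangle\le\Lambda^2$.
- The exceptional term, multiplied by $1-\varphi^2$, is also $O(\zeta_*\mathfrak f)$. On the support of $\varphi$ we have $\alpha=1$.

This proves (3.10).

To absorb $C_1qE$, let
$$\gamma=\big((C_1+1)q-\tfrac12c_1\mathfrak d\big)_+,\qquad M=\exp\Big(-\int_0^t\gamma(\xi(s))\,ds\Big).$$
The integral of $|k||\xi_h|/|\xi|^2$ along a characteristic is at most $\pi$. The term $\lambda^{-1}$ is dominated by $\mathfrak d$ outside a time interval of length $O(\lambda)$. Hence $M\approx1$.

The integrands defining $M$ and $\delta$ vanish unless $|\xi(s)|\lesssim\nu^{-1/2}$. Since $T\nu^{-1/2}\ll\nu^{-1}$, we have $M=1$ and $\delta=0$ on the support of $\varphi$.

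For $k\ne0$ we have $(B^2)^{\cdot}/B^2\le2\dot\Gamma-2\dot\delta$. The right side equals $-2\dot\Gamma$ when $|\xi|\le\vartheta\lambda\tau$. Elsewhere $\dot\Gamma\le C\vartheta\mathfrak d$. We now fix $\vartheta$ so small that
$$(B^2)^{\cdot}/B^2\le-2\dot\Gamma1_{k\ne0}+\tfrac12c_1\mathfrak d.$$

Multiply (3.10) by $MB^2$ and integrate. Use $\nu|\xi|^2\zeta_*^2\ge\mathfrak dE$, $\dot\Gamma\approx\tau^2/\lambda$, and $q\gtrsim\langle\xi\rangle^{-2}$ for $k\ne0$. Lemma 5 then gives
$$X_1^2\lesssim\varepsilon^2+\lambda^3X^3+\int_0^{t_*}\!\!\int B^2\zeta_*\mathfrak f+\int_0^{t_*}\big|\langle\varphi A(v\cdot\nabla\sigma),\varphi A\sigma\rangle\big|,\tag{3.11}$$
where $A=\Lambda^2\omega^2\omega_*$.

### 3.5 The two remaining integrals

A contribution to $\mathfrak f$ adds $O(\lambda^3X^3)$ to (3.11) if it satisfies any one of the following conditions.

- **(A)** It is supported in $k\ne0$, and $\|\tau^{-1}\mathfrak f\|_2\lesssim\lambda^{5/2}X^2$.
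- **(B)** $\|\langle\xi\rangle^{-1}\mathfrak f\|_2\lesssim\lambda^{3/2}X^2$.
- **(C)** $\|\mathfrak f\|_1\lesssim\lambda^3X^2$.

The terms with $G_1$ and $G_2$ satisfy (B), by (3.7). For the transport terms, (3.2) and (3.5) give
$$\|\tau^{-1}\Lambda^2(v\cdot\nabla\Phi)\|_2+\|\tau^{-1}\Lambda\langle k\rangle(v\cdot\nabla v_1^\circ)\|_2\lesssim(\lambda\cdot\lambda^{3/2}+\lambda^{1/2}\cdot\lambda^2)X^2.$$
This is (A) for outputs with $k\ne0$.

For outputs with $k=0$, we verify (C). Two nonzero input modes gain $e^{-\Gamma/2}$, and $\|\tau e^{-\Gamma/2}\|_{L^2_t}\lesssim\lambda^{1/2}$. Two zero input modes do not involve $b$, and contribute $O(T^{1/2}\lambda^{3/2}X^2)$ to $\|\mathfrak f\|_1$.

To apply these estimates to $f$, use $\langle\nu\xi\rangle^{-1}\lesssim\langle\nu\xi'\rangle^{-1}(1+\nu|\xi''|)$, where $\xi'$ is the frequency of $\sigma$. The extra term satisfies (C), since
$$\nu\|\Lambda^2\nabla v\|_2\|\Lambda^2\nabla\Phi\|_2\lesssim T\lambda^{1/2}X^2.$$

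The only transport term left is $v_{\ne}\cdot\nabla b$, which involves only $v_2$ and $v_3$. With the weight $\Lambda\langle k\rangle$ it satisfies (A), because $\langle k\rangle$ falls on $v_{\ne}$. With the weight $\lambda^{-1}\Lambda^2$ it satisfies (B), because $\Lambda\le\langle\xi\rangle$. In both cases we use $\|\tau^{-1}\Lambda\nabla b\|_\infty\lesssim\lambda X$ and (3.5).

For the last integral in (3.11), write $\varphi A=A_1A_2$, with $A_1=\varphi\Lambda^2$ and $A_2=\omega^2\omega_*$. Let $\xi=\xi'+\xi''$. Each $p\in\{\Lambda,\omega,\omega_*\}$ satisfies $|p-p'|\le p''$. Also $|\varphi-\varphi'||\xi'|\lesssim|\xi''|$ and $|\xi|\lesssim\min(\lambda\Lambda,T\omega)$. Consequently,
$$|A_1-A_1'||\xi'|\lesssim\lambda(\Lambda'\Lambda'')^2,\qquad A_2+T^{-1}|A_2-A_2'||\xi'|\lesssim\frac{A_2'A_2''}{\min(\omega',\omega'')^2}.$$
Commuting $\varphi A$ with $v$ and integrating by parts therefore gives
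$$|\langle\varphi A(v\cdot\nabla\sigma),\varphi A\sigma\rangle|\lesssim T\|Av\|_{L^2}\|A\sigma\|_{L^2}\|\varphi A\sigma\|_{L^2}.$$
Since $A\le\lambda^{1/2}B\Lambda^2$, the first two norms are $O(\lambda^{1/2}TX)$ and $O(\lambda X)$. The last is $O(\nu^{1/2}X)$ in $L^2_t$. The time integral is thus $O(T^{5/2}X^3)$. We conclude that
$$X_1^2\lesssim\varepsilon^2+\lambda^3X^3.$$

### 3.6 The streak

From $v_2=L\chi+g+\tilde g$,
$$(\partial_t-\nu\Delta)(b+\chi_0)=-g_0+(F_1-\tilde g-\nu\Delta\chi)_0.$$
Apply the heat energy estimate to $J(b+\chi_0)$ in $H^3$. Place $Jg_0$ in $L^1_tH^3$, and $J$ times the other terms in $L^2_tH^2$. By (3.7), (3.8) and $J|\chi_0|\le\Lambda|\sigma_0|$,
$$\|Jb(t)\|_{H^3}+\nu^{1/2}\|\nabla Jb\|_{L^2(0,t;H^3)}\lesssim\varepsilon+(1+t)X_1+\lambda^4X^2.$$
Hence $X_2\lesssim\varepsilon+X_1+\lambda^3X^2$, and (3.4) follows.

Thus $X\lesssim\varepsilon$ on $[0,T]$. For $k\ne0$ we have $B\ge e^{3\Gamma/4}\omega^2$. Together with (3.2) and (3.6), this proves (1.2) and (1.3) for $t\le T$. Using $\langle\xi\rangle^4\lesssim\lambda^2T^2\Lambda^2\omega^2$, we also obtain
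$$\|Z(T)\|_{H^3}\lesssim\varepsilon,\qquad \|b(T)\|_{H^4}\lesssim T\varepsilon,\qquad \|Z_{\ne}(T)\|_{H^4}\lesssim\nu^{148}\varepsilon.\tag{3.12}$$

## 4. The second time scale

Time norms are now taken over $[T,t_*]$. Put
$$\Theta=\min(\langle\xi\rangle,\lambda),\qquad \mathcal J=\langle\xi\rangle^2\Theta^2,\qquad D=\|\nabla\sigma\|_{H^2}+\|\nabla v^\circ\|_{H^3}.$$
Let $\varepsilon_1=K\varepsilon$ with $K$ large. We take $\nu$ and $\varepsilon/\nu$ small in terms of $K$. Assume
$$\|Z\|_{L^\infty H^3}+\nu^{1/2}\|D\|_{L^2}\le\varepsilon_1,\tag{H1}$$
$$\|\mathcal J\nabla b\|_{L^\infty L^2}+\nu^{1/2}\|\mathcal J\nabla^2b\|_{L^2L^2}\le\varepsilon_1/\nu,\tag{H2}$$
$$\|Z_{\ne}(t)\|_{H^{-1}}\le\nu^{100}\varepsilon_1e^{-c_2(t-T)/\lambda}.\tag{H3}$$
The constant $c_2$ is fixed in Section 4.3. By (3.12), these bounds hold strictly at $t_*=T$. We will replace $\varepsilon_1$ by $C\varepsilon$ in all three, with $C$ independent of $K$.

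Interpolation between (H1) and (H3) gives
$$\|Z_{\ne}\|_{H^2}\lesssim\nu^{25}\varepsilon_1e^{-c_2(t-T)/(4\lambda)},\quad \|Z_{\ne}\|_{H^{11/4}}\lesssim\nu^6\varepsilon_1,\quad \|v_{\ne}\|_{L^2H^3}\lesssim\nu^{19}\varepsilon_1.\tag{4.1}$$

With $U=y+b$ and $D_t=\partial_t+U\partial_x+v^\circ\cdot\nabla$, the equations become
$$D_t\sigma+\operatorname{div}v^\circ=0,\qquad D_tv^\circ+\nabla(\sigma+G_1)=(1+G_2)\mathcal Av^\circ+Se_1,\tag{4.2}$$
$$\partial_tb+v_0^\circ\cdot\nabla U=\nu(1+G_{2,0})\Delta b+\mathcal R,\tag{4.3}$$
where
$$\mathcal R=\big(-v_{\ne}\cdot\nabla v_{1,\ne}+G_{2,\ne}(\mathcal Av_{\ne})_1\big)_0,\qquad S=-v_{\ne}\cdot\nabla U+\nu G_{2,\ne}\Delta b-\mathcal R.$$
By (4.1),
$$\|(S,\mathcal R)\|_{L^2H^2}\lesssim\nu^{19}\varepsilon_1.\tag{4.4}$$

### 4.1 Improvement of (H1)

Apply $\nabla^i$ to (4.2), for $i=1,2,3$, and test against $\nabla^iZ$. The commutator with $U\partial_x$ contributes $O(\|Z_{\ne}\|_{H^3}^2)$. Transport by $v^\circ$ contributes $O(\varepsilon_1D^2)$. So do the terms with $G_1$ and $G_2$, after one integration by parts.

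At order zero, use the physical energy
$$\int\Big(\tfrac12\rho|v^\circ|^2+\rho\int_1^\rho\frac{P(s)-P(1)}{s^2}\,ds\Big).$$
Its only source is $\int\rho Sv_{1,\ne}$.

Next let $\Pi$ be either the identity or the projection onto $k\ne0$. From (4.2),
$$\frac d{dt}\langle\Pi v^\circ,\nabla\sigma\rangle_{H^2}+\tfrac12\|\Pi\nabla\sigma\|_{H^2}^2\lesssim\|\Pi\nabla v^\circ\|_{H^2}^2+\nu^2D^2+\|S\|_{H^2}^2.\tag{4.5}$$
Here the two terms with undifferentiated $U$ cancel. The remaining commutators with $U\partial_x$ are $O(\|v_{\ne}\|_{H^3}\|\sigma_{\ne}\|_{H^3})$.

For the projection onto $k\ne0$, (4.1), (4.4) and (4.5) give $\|Z_{\ne}\|_{L^2H^3}^2\lesssim\nu\varepsilon_1^2$. For the identity, add $c\nu$ times (4.5) to the preceding energy estimates. Since $\varepsilon_1\ll\nu$,
$$\|Z\|_{L^\infty H^3}^2+\nu\|D\|_{L^2}^2\lesssim\varepsilon^2+\|Z_{\ne}\|_{L^2H^3}^2+\nu^{-1}\|S\|_{L^2H^2}^2\lesssim\varepsilon^2.\tag{4.6}$$

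### 4.2 Improvement of (H2)

First consider $|\xi|\ge k_0$. The weight $\mathcal J$ is increasing and doubling, $\mathcal J^{-1}\in L^2$, and
$$\mathcal J\le\min\{\langle\xi\rangle^4,\ \lambda\langle\xi\rangle^3,\ \lambda^2\langle\xi\rangle^2\}.$$
In each product in (4.3), put $\mathcal J$ on the factor of larger frequency. That frequency is at least $k_0/2$. This gives
$$\|1_{|\xi|\ge k_0}\mathcal J(\partial_t-\nu\Delta)b\|_{L^2}\lesssim D+\varepsilon_1\|\mathcal J\nabla^2b\|_{L^2}+\lambda^2\|\mathcal R\|_{H^2}.$$
By the heat energy estimate and (4.6), these frequencies contribute at most
$$C\big(\lambda T\varepsilon+\varepsilon/\nu+(\varepsilon_1/\nu)^2\big)\lesssim\varepsilon/\nu$$
to the left side of (H2).

Frequencies $|\xi|<k_0$ belong to $b_{00}$. Set $\varrho=\rho_{00}$ and $\mathsf v=(\rho v_2)_{00}/\varrho$, so that $\partial_t\varrho+\partial_y(\varrho\mathsf v)=0$. Poincaré's inequality in $(x,z)$ gives $\|\mathsf v-v_{2,00}\|_{L^2}\lesssim\varepsilon_1D$ and $\|\nabla(b-b_{00})\|_{L^2}\lesssim\|\nabla^2b\|_{L^2}$. Averaging (4.3) therefore yields
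$$(\partial_t+\mathsf v\partial_y)U_{00}=\nu\partial_y^2b_{00}+\mathcal R_1,\qquad \|\mathcal R_1\|_{L^2}\lesssim\varepsilon_1(D+\|\nabla^2b\|_{L^2})+\|\mathcal R\|_{L^2}.$$
The bounded function $p=\varrho^{-1}\partial_yU_{00}-1$ satisfies
$$\varrho(\partial_t+\mathsf v\partial_y)p=\partial_y(\nu\partial_y^2b_{00}+\mathcal R_1),\qquad \partial_y^2b_{00}=\varrho\,\partial_yp+(1+p)\partial_y\varrho.$$
Hence
$$\frac d{dt}\int\varrho p^2+\nu\|\partial_yp\|_{L^2}^2\lesssim\nu D^2+\nu^{-1}\|\mathcal R_1\|_{L^2}^2.$$
The low frequencies thus contribute $O(T\varepsilon+(\varepsilon_1/\nu)^2)$. This improves (H2).

### 4.3 Improvement of (H3)

Here $k\ne0$, and $\|\cdot\|$ is the $L^2$ norm. Put
$$\tilde v=(n_1v_1,v_2,v_3),\qquad \tilde Z=(\sigma,\tilde v),\qquad \tilde Z_*=|\tilde v|+\langle\nu\xi\rangle^{-1}|\sigma|.$$
For a large constant $C_2$, define
$$\mathsf E=E_a+C_2|u_2|^2+|u_3|^2\approx|\tilde Z|^2.$$
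The couplings from $u_2$ into $E_a$ and $u_3$ are $O(C_2^{-1/2}|n_1|\mathsf E)$. The term containing $\nu\mu$ is absorbed by viscosity. Thus Lemma 3 and (2.2) give, apart from forcing,
$$\dot{\mathsf E}+c\nu|\xi|^2\tilde Z_*^2\le\Big(\max(4n_1n_2,-n_1n_2)+\tfrac1{10}|n_1|+C_3n_1^2\Big)\mathsf E.\tag{4.7}$$
A forcing $(f,F)$ contributes
$$2\varphi^2\operatorname{Re}(f\bar\sigma)+O\big(\tilde Z_*(\langle\nu\xi\rangle^{-1}|f|+|n_1F_1|+|F_2|+|F_3|)\big).\tag{4.8}$$

**The monotone weight.** Let $\tilde k=\operatorname{sgn}(k)\max(|k|,\nu|l|)$. Let $s$ be $\eta/\tilde k$ truncated to $[-C_4\lambda,C_4\lambda]$, with $C_4$ large. Then $\dot s\le0$ and $|n_1|\le\langle s\rangle^{-1}$. Define
$$m=\exp\int_0^s\Big(\frac{2.1\cdot1_{s'>0}+0.6\cdot1_{s'<0}}{\langle s'\rangle}+\frac{C_3}{\langle s'\rangle^2}\Big)ds',\qquad \tilde m=m\langle s\rangle^{-1/2}.$$

Where $s$ is untruncated and $\tilde k=k$, we have $\dot s=-1$, and $s$ has the sign of $n_1n_2$. There $-(m^2)^{\cdot}/m^2$ exceeds the rate in (4.7) by at least $1/(10\langle s\rangle)$. Elsewhere $\mathfrak d$ exceeds a large multiple of $\langle s\rangle^{-1}$. Therefore
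$$\frac d{dt}\int m^2\mathsf E+c\mathscr D\le\text{forcing terms},\qquad \mathscr D=\|\tilde m\tilde Z\|^2+\nu\|m|\xi|\tilde Z_*\|^2.\tag{4.9}$$
Note that
$$\|m\tilde Z\|^2\lesssim\lambda\mathscr D,\qquad \|m|\xi|\tilde Z_*\|^2\le\lambda^3\mathscr D,\qquad \|\varphi m\sigma\|^2\lesssim\nu\mathscr D.\tag{4.10}$$

Now let $k=k'$, and evaluate $\Theta$ at $\xi-\xi'$. We have $|\nabla_{\eta,l}s|\lesssim1/|\tilde k|$, so $|s-s'|\lesssim\min(|\xi-\xi'|/|k|,\lambda)$. Also $m\approx\langle s\rangle^{2.1}$ for $s\ge0$, and $m\approx\langle s\rangle^{-0.6}$ for $s\le0$. It follows that
$$\frac m{m'}+\frac{\tilde m}{\tilde m'}\lesssim\Theta^{2.7},\qquad \frac{m|\xi'|}{m'|\xi|}\lesssim\Theta^{1.7}\langle\xi-\xi'\rangle.\tag{4.11}$$
The second bound follows from the first unless $|\xi'|>2|\xi|$. In that case use $m\lesssim|\xi|\Theta^{1.1}$ and $1/m'\lesssim\Theta^{0.6}$.

We now show that every forcing term is a small multiple of $\mathscr D$.

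**The streak terms.** These are $-b\partial_xZ_{\ne}$ and $-(v_{\ne}\cdot\nabla b)e_1$. Since $\hat b$ lives on a two-dimensional frequency set, (H2) and Cauchy–Schwarz give
$$\|\Theta^{2.7}\widehat{\nabla b}\|_{L^1}\lesssim\varepsilon_1/\nu.\tag{4.12}$$
The second streak term involves only $v_2$ and $v_3$, and it enters (4.8) with the factor $|n_1|\le\langle s\rangle^{-1}$. By (4.11), it contributes $O(\varepsilon_1/\nu)\|\tilde m\tilde Z\|^2$.

For the first term, let $\Sigma(\xi)$ be the Hermitian matrix of $\mathsf E$ in the variables $Y=(\sigma,kv_1,v_2,v_3)$. Put $(p_i)=(1,|\xi|^{-1},1,1)$. From the definitions,
$$|\Sigma_{ij}|+|\xi||\nabla_{\eta,l}\Sigma_{ij}|\lesssim p_ip_j.$$
Because $b\partial_x$ is skew-adjoint, the contribution equals $-\langle[m^2\Sigma,b]\partial_xY,Y\rangle$. We claim that
$$|k|\,|(m^2\Sigma_{ij})-(m^2\Sigma_{ij})'|\lesssim|\xi-\xi'|\max(\tilde m,\tilde m')^2p_ip_j'.\tag{4.13}$$
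By symmetry, assume $|\xi|\le|\xi'|$.

If $|\xi-\xi'|\ge|\xi'|/2$, estimate the two terms separately. Use $|k|m^2\le|\xi|\tilde m^2$, $|\xi|p_j\le|\xi'|p_j'$ and $p_i'\le p_i$.

Otherwise, the frequencies on the segment from $\xi$ to $\xi'$ have comparable size. Since $\tilde m$ is comparable to an increasing function of $s$, the mean value theorem gives
$$|k||m^2-(m')^2|\lesssim|\xi-\xi'|\max(\tilde m,\tilde m')^2,\qquad |k|m^2|\Sigma_{ij}-\Sigma_{ij}'|\lesssim|\xi-\xi'|\tilde m^2p_ip_j.$$
This proves (4.13).

By (4.11), $\max(\tilde m,\tilde m')^2\lesssim\Theta^{2.7}\tilde m\tilde m'$. Young's inequality and (4.12) now bound the commutator by $C(\varepsilon_1/\nu)\mathscr D$.

**The other linear terms.** The remaining parts of $f_{\ne}$ and $F_{\ne}$ that are linear in $Z_{\ne}$ are
$$\begin{aligned}f^{\rm lin}&=-v_0^\circ\cdot\nabla\sigma_{\ne}-v_{\ne}\cdot\nabla\sigma_0,\\ F^{\rm lin}&=-v_0^\circ\cdot\nabla v_{\ne}-v_{\ne}\cdot\nabla v_0^\circ-\nabla(G_1'(\sigma_0)\sigma_{\ne})+G_2(\sigma_0)\mathcal Av_{\ne}+G_2'(\sigma_0)\sigma_{\ne}\mathcal Av_0.\end{aligned}$$

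If $\phi(y,z)$ has $\|\phi\|_{H^3}\lesssim\nu$, then $\|\Theta^{1.7}\langle\xi\rangle\hat\phi\|_{L^1}\lesssim\lambda^{0.8}\nu=\lambda^{-2.2}$. By (4.11), multiplication by $\phi$ has operator norm $O(\lambda^{-2.2})$ for both weights $m$ and $m/|\xi|$. Multiplication by $\nabla\phi$ has operator norm $O(\lambda^{-1.2})$ for the weight $m$.

With (4.10), this bounds the first three terms of $F^{\rm lin}$ and the second term of $f^{\rm lin}$ by $C\lambda^{-0.2}\mathscr D$. For the pressure term, the derivative is placed on $\tilde Z_*$. The same bound holds for the contribution of
$$v_0^\circ\cdot\nabla\sigma_{\ne}=\operatorname{div}(v_0^\circ\sigma_{\ne})-\sigma_{\ne}\operatorname{div}v_0^\circ$$
to the second summand of (4.8).

For its contribution to the first summand, note that $|\nabla_{\eta,l}(\varphi m)|\lesssim m/(\nu|\xi|)$, because $\nu|\xi|\lesssim|\tilde k|$ wherever $s$ is untruncated. Hence
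$$|\varphi m-(\varphi m)'|\,|\xi'|\lesssim|\xi-\xi'|\,\Theta^{2.7}m'|\xi'|\langle\nu\xi'\rangle^{-1}.$$
Indeed, this follows from (4.11) if $|\xi-\xi'|\ge|\xi'|/2$. Otherwise the left side vanishes unless $|\xi'|\gtrsim1/\nu$, and the mean value theorem applies. Commuting, integrating by parts and using (4.10) gives $O(\lambda^{-1.2}\mathscr D)$.

For $G_2(\sigma_0)\mathcal Av_{\ne}$, put one derivative on $\tilde Z_*$ and use $\sup m/\inf m\lesssim\lambda^{2.7}$. Multiplication by $G_2(\sigma_0)$ has norm $O(\nu)$ on $H^{-1}$ and $H^{-2}$. Moreover,
$$\|(\mathcal Av_{\ne})_{2,3}\|_{H^{-1}}+\|\partial_x(\mathcal Av_{\ne})_1\|_{H^{-2}}\lesssim\nu\||\xi|\tilde v\|.$$
The contribution is therefore $O(\lambda^{-0.3}\mathscr D)$.

Finally, $\phi=G_2'(\sigma_0)\mathcal Av_0$ equals $-\nu\Delta b\,e_1$ plus a term of size $O(\nu^2)$ in $H^1$. By (H2), $\|\Theta^{2.7}\phi\|_{H^1}\lesssim\nu\lambda^{0.7}$. The product estimate $H^1\cdot L^2\subset H^{-1}$ and (4.10) again give $O(\lambda^{-0.3}\mathscr D)$.

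**The nonlinear terms.** The rest of the forcing is at least quadratic in $Z_{\ne}$. Use $H^{11/4}\subset W^{1,\infty}\cap W^{2,3}$, $L^{6/5}\subset H^{-1}$ and $\|\nabla^2v_0\|_{L^3}\lesssim1$. These give
$$\|f^{\rm nl}\|_{L^2}+\|F^{\rm nl}\|_{H^{-1}}\lesssim\|Z_{\ne}\|_{L^2}\|Z_{\ne}\|_{H^{11/4}}.$$
Since $|v_1|\lesssim|\xi||\tilde v|$, we have $\|mZ_{\ne}\|^2\lesssim\nu^{-1}\mathscr D$. By (4.1), the contribution is $O(\lambda^{2.7}\nu^{5}\mathscr D)$.

**Conclusion.** All forcing terms in (4.9) are absorbed. By (4.10), for some $c_2>0$ independent of $K$,
$$\frac d{dt}\int m^2\mathsf E+\frac{2c_2}\lambda\int m^2\mathsf E\le0.$$
Together with (3.12), this gives
$$\|Z_{\ne}(t)\|_{H^{-1}}\lesssim\lambda^{2.7}\nu^{148}\varepsilon\,e^{-c_2(t-T)/\lambda},$$
which improves (H3).

The bootstrap closes. By (4.3), $\|b\|_{L^2}$ is bounded on bounded time intervals, so the solution is global. For $t\ge T$, (H1) and (H2) give (1.2). Estimate (1.3) follows from (4.1), because passing to the sheared profile costs $O(t^2)$ and $e^{T/\lambda}\le\nu^{-1}$.

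## 5. The uniform bound and the lower bound

### Proof of (1.4)

Let $\Pi$ be a smooth frequency cutoff, equal to $1$ near $0$ and supported in $|\xi|<\min(1,k_0)$. Its range consists of functions of $y$ alone. By (1.2) and (1.3), only $\Pi v_1$ remains to be bounded.

Set $W=\Pi(\rho-1,\rho v_2,\nu\partial_yv_1)$. Then
$$\partial_tW_1+\partial_yW_2=0,\qquad (\partial_t-\tilde\nu\partial_y^2)W_2+\partial_yW_1=\partial_y\mathcal Q_1,\qquad (\partial_t-\nu\partial_y^2)\Pi v_1+W_2=\mathcal Q_2,$$
where
$$\begin{aligned}\mathcal Q_1&=-\Pi\big(\rho v_2^2+P(\rho)-P(1)-(\rho-1)+\tilde\nu\partial_y((\rho-1)v_2)\big),\\ \mathcal Q_2&=\Pi\big((\rho-1)v_2-v_2\partial_yv_1-(v_3-v_{3,00})\partial_zv_1+G_2(\mathcal Av)_1\big).\end{aligned}$$

In the slow time $s=\nu t$, define
$$\varepsilon\mathsf y(s)=\|W\|_{L^2},\qquad \varepsilon\mathsf h(s)=\|(1-\Pi)(\rho-1,\rho v_2,v_3)\|_{L^2}+\nu\|\nabla^2v\|_{L^2}.$$
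For $t\le T$, Section 3 gives $\mathsf h\lesssim\lambda^{1/2}$, and $\nu T\lambda^{3/2}\le1$. For $t\ge T$, Section 4 bounds $\mathsf h$ in $L^2(ds)\cap L^\infty$. Hence $\|\mathsf h\|_{L^3(ds)}\lesssim1$. Moreover,
$$\|\widehat{\mathcal Q}_1\|_{L^\infty}+\nu\|\widehat{\mathcal Q}_2\|_{L^\infty}\lesssim\varepsilon^2(\mathsf y^2+\mathsf h^2).$$

The linear symbol for $W$ is $O(|\eta|)$. Its eigenvalues are $-\nu\eta^2$ and
$$\kappa_\pm=\pm i\eta\sqrt{1-\tilde\nu^2\eta^2/4}-\tilde\nu\eta^2/2,$$
which are separated by $c|\eta|$. Its propagator is therefore $O(e^{-c\nu\eta^2t})$. The components $W_1(0),W_2(0)$ are $O(\varepsilon)$ in $L^1$, and $W_3(0)$ is the derivative of a function that is $O(\varepsilon)$ in $L^2$. Duhamel's formula gives
$$\mathsf y\le C_5\langle s\rangle^{-1/4}+C\frac\varepsilon\nu\,\langle\cdot\rangle^{-3/4}*(\mathsf y^2+\mathsf h^2),$$
with convolution on the half-line.

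Put $\mathsf y_1=(\mathsf y-2C_5\langle s\rangle^{-1/4})_+$. Since $\langle\cdot\rangle^{-3/4}*\langle\cdot\rangle^{-1/2}\lesssim\langle\cdot\rangle^{-1/4}$ and $\varepsilon/\nu$ is small,
$$\mathsf y_1\lesssim\frac\varepsilon\nu\,\langle\cdot\rangle^{-3/4}*(\mathsf y_1^2+\mathsf h^2).$$
Young's inequality $L^{3/2}*L^{3/2}\subset L^3$ and continuity give $\|\mathsf y_1\|_{L^3}\lesssim1$. The Fourier transform of the Duhamel part of $\Pi v_1$ is then bounded in $L^1_\eta$ by
$$C(\varepsilon/\nu)^2\,\langle\cdot\rangle^{-1/2}*\big(\langle\cdot\rangle^{-1/2}+\mathsf y_1^2+\mathsf h^2\big)\lesssim(\varepsilon/\nu)^2.$$

The free part of $\Pi v_1$ is $e^{\nu t\partial_y^2}\Pi v_{1,in}$ plus multipliers applied to $W_1(0)$ and $W_2(0)$. These multipliers are combinations of $(e^{\kappa_\pm t}-e^{-\nu\eta^2t})/(\kappa_\pm+\nu\eta^2)$, with coefficients that are constant up to $O(\nu\eta)$. Up to an error $O(\nu)$, they are therefore constant linear combinations of
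$$\eta^{-1}\big(e^{\pm i\eta t-\tilde\nu\eta^2t/2}-e^{-\nu\eta^2t}\big).$$
The corresponding kernels are multiples of differences of two Gaussian distribution functions, so they are uniformly bounded. Thus the free part is $O(\varepsilon)$ in $L^\infty$. This completes the proof of Theorem 1. ∎

### Proof of Proposition 2

Take $v^*=(0,\partial_z\phi,-\partial_y\phi)$, where $\phi\in C_c^\infty(\mathbb R\times\mathbb T)$ and $\partial_z\phi\not\equiv0$, normalized in $H^5$. The solution is independent of $x$. By (1.2),
$$\|(f,F_2,F_3)\|_{L^2}\lesssim\varepsilon^2,\qquad \|F_1\|_{L^2}\lesssim\varepsilon^2/\nu.$$
The linear semigroup for $(\sigma,v_2,v_3)$ is a contraction on $L^2$, and $v^*$ is divergence free. Hence $v_2=\varepsilon e^{\nu t\Delta}v_2^*+O_{L^2}(\varepsilon^2t)$. Solving the equation for $v_1$ gives
$$v_1(1/\nu)=-\frac\varepsilon\nu\,\partial_ze^\Delta\phi+O_{L^2}(\varepsilon^2/\nu^2).$$
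Pair this identity with $\partial_ze^\Delta\phi$. Both this function and $e^\Delta\phi$ lie in $L^1$. For small $\varepsilon/\nu$, the pairing gives the lower bound for $\|v_1\|_{L^\infty}$. Integrating by parts gives the lower bound for $\|\partial_zv_1\|_{L^\infty}$. ∎

## References

[ADM] P. Antonelli, M. Dolce, P. Marcati, *Linear stability analysis of the homogeneous Couette flow in a 2D isentropic compressible fluid*, Ann. PDE 7 (2021); arXiv:2101.01696.

[BGM] J. Bedrossian, P. Germain, N. Masmoudi, *On the stability threshold for the 3D Couette flow in Sobolev regularity*, Ann. of Math. 185 (2017); arXiv:1511.01373.

[FS] F. Faure, J. Sjöstrand, *Upper bound on the density of Ruelle resonances for Anosov flows*, Comm. Math. Phys. 308 (2011).

[GNRS] E. Grenier, T. Nguyen, F. Rousset, A. Soffer, *Linear inviscid damping and enhanced viscous dissipation of shear flows by using the conjugate operator method*, arXiv:1804.08291.

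[HLX] F. Huang, R. Li, L. Xu, *Nonlinear stability threshold for compressible Couette flow*, arXiv:2409.01142.

[LWXZ] R. Li, F. Wang, L. Xu, Z. Zhang, *Nonlinear stability threshold for 3D compressible Couette flow*, arXiv:2605.07538.

[LWZ] M. Li, C. Wang, Z. Zhang, *Nonlinear stability of 2-D Couette flow for the compressible Navier–Stokes equations at high Reynolds number*, arXiv:2508.07291.

[MN] A. Matsumura, T. Nishida, *The initial value problem for the equations of motion of viscous and heat-conductive gases*, J. Math. Kyoto Univ. 20 (1980).

[WZ] D. Wei, Z. Zhang, *Transition threshold for the 3D Couette flow in Sobolev space*, Comm. Pure Appl. Math. 74 (2021); arXiv:1803.01359.

[ZZZ] L. Zeng, Z. Zhang, R. Zi, *Linear stability of the Couette flow in the 3D isentropic compressible Navier–Stokes equations*, arXiv:2105.10200.
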